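\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\B}{\mathcal B}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Global isometric embeddings of mixed type]
{Global isometric embeddings of surfaces whose curvature changes sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth isometric embeddings into $\R^3$ of arbitrarily large compact pieces of surfaces whose Gauss curvature $K$ changes sign. The surface is assumed to be foliated by geodesics, and the only condition on $K$ concerns the points where a leaf is tangent to $\{K=0\}$. In particular, a convex disc without conjugate points, on which $0$ is a regular value of $K$, embeds once finitely many arbitrarily small holes are punched in it. No holes are needed when a convex core of positive curvature is surrounded by negative curvature. We also obtain global smooth solutions of the Monge-Amp\`ere equation of mixed type, and match them to exact isometries of shallow shells.
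\end{abstract}

\maketitle

\section{Introduction}

A thin sheet which has grown unevenly carries a Riemannian metric. Its elastic energy is of the order of pure bending exactly when this metric has a $W^{2,2}$ isometric immersion in $\R^3$ \cite{LP}. In the theory of shallow shells of Lewicka, Mahadevan and Pakzad \cite{LMP}, the same role is played by the constraint $\det\nabla^2v=\det\nabla^2v_0$, and a central step is the matching of its solutions to exact isometries. That step is carried out in \cite{LMP} for convex shells. As the authors point out, a general geometry leads to nonlinear equations of mixed type, for which few methods exist.

The global theory of isometric embeddings in $\R^3$ is likewise concerned mostly with curvature of one sign; see \cite{HH}. For $K>0$ there is the solution of Weyl's problem \cite{Ni}. For $K<0$, Poznyak \cite{Po} immersed every geodesic disc of a complete simply connected surface, and Hong \cite{Ho} immersed complete surfaces under a decay condition. When $K$ changes sign, most results are local. Lin \cite{Lin} treated a neighbourhood of a point where $K=0$ and $dK\ne0$ (see also \cite{NM,Han}), Han and Khuri \cite{HK} treated more degenerate points, and Dong \cite{Do} a neighbourhood of a curve. Special metrics on the torus are studied in \cite{HL}. In 2026 it was shown that a smooth metric may have no local isometric immersion at all \cite{OA,C2}.

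Here we prove a global existence theorem for an open class of metrics of mixed type, with no smallness assumption on the domain or on the curvature. We know of no earlier result of this kind. The surface is rolled into a thin scroll, with the leaves of a geodesic foliation nearly parallel to the axis. The characteristics then run back and forth along the leaves and drift slowly across them. We show that the equations can be solved on every compact set which avoids certain points where a leaf touches the curve $\{K=0\}$.

Section 2 describes the setting. The results are stated in Section 3 and discussed in Section 4. Section 5 contains the main estimate, which is applied to the linearized equations in Section 6. Section 7 sets up the iteration, and Sections 8 and 9 complete the proofs.

\section{Surfaces foliated by geodesics}

Smooth means $\mathcal C^\infty$ throughout. On an open set $\mathcal O\subset\R^2$, consider a smooth metric and its Gauss curvature:
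\begin{equation}\label{g}
g=B(x,y)^2dx^2+dy^2,\qquad B>0,\qquad K=-B_{yy}/B.
\end{equation}
The lines $x=\mathrm{const}$ are geodesics, and we call them leaves. For a smooth function $K$ and $x_0\in\R$, define the closed set:
\begin{equation}\label{Sigma}
\Sigma(K,x_0)=\big\{K=0,\quad K_y=0,\quad (x-x_0)K_x\ge0\big\}.
\end{equation}
Thus a zero of $K$ lies outside $\Sigma(K,x_0)$ if the curve $\{K=0\}$ crosses the leaf transversally, or if it is tangent to the leaf and $\nabla K$ points towards the line $x=x_0$.

We call a surface $M$ without boundary \emph{simple} if for each $P\in M$ the map $\exp_P$ is a diffeomorphism of its domain onto $M$. Complete simply connected surfaces without conjugate points are simple. So is a slight enlargement of a compact disc with strictly convex boundary and without conjugate points. A compact subset of a simple surface lies in a closed disc, and polar coordinates centered outside this disc bring the metric to the form (\ref{g}).

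We look for embeddings of the form:
\begin{equation}\label{scroll}
u=\Big(\e\rho\cos\frac\phi\e,\ \e\rho\sin\frac\phi\e,\ z\Big),\qquad 0<\e\ll1.
\end{equation}
In terms of $U=(z,\phi,\rho)$, the isometry equation is:
\begin{equation}\label{iso}
g_U:=dz^2+\rho^2d\phi^2+\e^2d\rho^2=g.
\end{equation}
At $\e=0$ it is solved by $U_0=(y,x,B)$. The linearization of (\ref{iso}) behaves like $\partial_y^2+\e^2K\partial_x^2$, so the perturbation is singular and of mixed type.

\section{The main results}

\begin{theorem}\label{main}
Let $g$ be as in (\ref{g}). Let $E\subset\mathcal O$ be a compact set which is disjoint from $\Sigma(K,x_0)$ for some $x_0\in\R$. Then a neighbourhood of $E$ has a smooth isometric embedding in $\R^3$.
\end{theorem}

The set $E$ need not be simply connected, and $K$ may change sign any number of times along each leaf. In intrinsic terms, we obtain:

\begin{corollary}\label{cor}
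Let $M$ be a simple surface with $dK\ne0$ on $\{K=0\}$, and let $E\subset M$ be compact.
\begin{itemize}
\item[(i)] There is a finite set $S\subset E\cap\{K=0\}$ such that every compact subset of $E\setminus S$ has a neighbourhood which embeds smoothly and isometrically in $\R^3$.
\item[(ii)] If $\{K\ge0\}$ is compact and geodesically convex, then a neighbourhood of the whole of $E$ embeds smoothly and isometrically in $\R^3$.
\end{itemize}
\end{corollary}

The next result concerns the Monge-Amp\`ere constraint and the matching property of \cite{LMP}.

\begin{theorem}\label{MA}
Let $f\in\mathcal C^\infty(\R^2)$, and let $\Omega$ be a bounded open set with $\bar\Omega\cap\Sigma(f,x_0)=\emptyset$ for some $x_0$.
\begin{itemize}
\item[(i)] There exists $v\in\mathcal C^\infty(\R^2)$ with $\det\nabla^2v=f$ in $\Omega$, and with $\inf_\Omega v_{xx}$ as large as we wish.
\item[(ii)] If $f=\det\nabla^2v_0$ with $v_0\in\mathcal C^\infty(\R^2)$, then $v$ in (i) can be chosen so that for all small $h>0$ there are $w_h\in\mathcal C^\infty(\bar\Omega,\R^3)$, equibounded in $\mathcal C^3$, with:
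\end{itemize}
\begin{equation}\label{match}
\nabla(\mathrm{id}+hve_3+h^2w_h)^T\nabla(\mathrm{id}+hve_3+h^2w_h)
=\nabla(\mathrm{id}+hv_0e_3)^T\nabla(\mathrm{id}+hv_0e_3).
\end{equation}
\end{theorem}

Both theorems rest on one linear result. Let $\theta\ge1$ be a frequency parameter. We write $f\in\B_j$ if:
\begin{equation}\label{B}
\|\nabla^if\|_{L^\infty}\le M_i\,\theta^{\max\{i-j,0\}}\qquad\forall i\ge0,
\end{equation}
with constants $M_i$ independent of $\e$ and $\theta$. We also set:
$$|f|_{s,\theta}=\sum_{i=0}^s\theta^{-i}\|f\|_{W^{i,2}(\Omega)}.$$

\begin{theorem}\label{lin}
Let $Q$ be a bounded open rectangle and $\Omega\Subset Q$ an open set with smooth boundary. Let $B>0$ and $K$ be any two smooth functions on $\bar Q$ with $\bar\Omega\cap\Sigma(K,x_0)=\emptyset$, and let $\Gamma^0$ be the Christoffel symbols of $B^2dx^2+dy^2$. Given $M_0,\dots,M_6$, there is an integer $j\ge6$ with the following property. Given also $M_i$ for $i>6$, there are $\e_0>0$ and constants $C_s$, where $\e_0$ involves only the $M_i$ with $i\le j$, such that the following holds.

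Let $\e\le\e_0$, $s\in\mathbb N$ and $\theta\ge\max\{1/\e,C_s\}$. Let $\nabla$ be a torsion-free connection on $Q$ with Christoffel symbols $\Gamma$, and let $\Pi$ be a symmetric tensor, satisfying with the constants $M_i$:
\begin{equation}\label{hyp}
\Gamma-\Gamma^0\in\e^2\B_j,\qquad \Pi-B\,dx^2\in\e^2\B_j,\qquad \det\Pi-\e^2B^2K\in\e^4\B_j.
\end{equation}
Then for every smooth symmetric tensor $F$ on $\bar\Omega$ there are a $1$-form $w$ and a function $\zeta$ with:
\begin{equation}\label{lineq}
\sym\nabla w-\zeta\Pi=F\ \mbox{ in }\Omega,\qquad |w|_{s,\theta}+|\zeta|_{s,\theta}\le C_s\theta^j|F|_{s+j,\theta}.
\end{equation}
\end{theorem}

\section{Remarks on the hypotheses and the method}

\begin{remark}
If $K<0$ then $\Sigma$ is empty, and Theorem \ref{main} gives Poznyak's theorem for smooth metrics. A point where $K=0$ and $dK\neq0$ lies outside $\Sigma(K,x_0)$ for a suitable $x_0$, which gives the local results of \cite{Lin,NM}. In Theorem \ref{MA} we may rotate the coordinates and take $x_0$ large. Hence $\det\nabla^2v=f$ is solvable whenever $\nabla f\neq 0$ on $\bar\Omega\cap\{f=0\}$ and $\nabla f/|\nabla f|$ omits one direction on this set.
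\end{remark}

\begin{remark}
Neither hypothesis of Theorem \ref{main} can simply be dropped. There are positively curved discs without isometric immersions \cite{GR}, and the examples of \cite{OA,C2} are locally of the form (\ref{g}). The condition on $\Sigma$ distinguishes the two signs of curvature. A strictly convex island has two points of tangency with the leaves. If $K>0$ inside, both are admissible for a central $x_0$. If $K<0$ inside, at least one belongs to $\Sigma$. We do not prove here that the resulting hole is necessary.
\end{remark}

\begin{remark}
By \cite{LP}, a non-Euclidean plate whose midplate is a smooth domain covered by Corollary \ref{cor} has thickness-averaged energy at most of the order of its thickness squared. Theorem \ref{MA} (ii) matches the nearly cylindrical solutions that we construct. It does not match all solutions of the constraint, and so it does not settle the $\Gamma$-convergence conjecture of \cite{LMP}.
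\end{remark}

\begin{remark}
A small parameter which makes the two asymptotic directions nearly coincide was used by Poznyak \cite{Po}. First order multipliers go back to Friedrichs \cite{Fr}, and were applied to local embeddings in \cite{Lin,Han,HK}. The positivity gained at tangency points from a high Sobolev order is the mechanism of radial point estimates \cite{Va}. The iteration is of Nash-Moser type. The new ingredient is the global estimate of Lemma \ref{energy}, whose range of $\e$ is the same for all orders of differentiability.
\end{remark}

\section{An energy estimate of mixed type}

In this section we work on the strip $\R\times(-T,T)$ with coordinates $(x,t)$, and $\|\cdot\|$ is the $L^2$ norm. A \emph{coefficient} is a real function in $\B_j$ which equals a constant for $|x|\ge R$. An \emph{elementary operator} is a finite sum of operators $f\mapsto\alpha f$ and $f\mapsto\alpha\int_{-T}^t\tilde\alpha f\,dt'$, where $\alpha,\tilde\alpha$ are coefficients. Given coefficients $k,\gamma,\chi$ and elementary operators $T_i$, put:
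\begin{equation}\label{PQ}
\begin{split}
\mathcal Pp&=p_{tt}+\e^2\big(kp_{xx}+2k\gamma p_{xt}+T_1p_x+T_2p_t+T_0p\big),\\
\mathcal Qp&=\chi p_x+T_3p.
\end{split}
\end{equation}
We assume that $k$ has compact support in the strip, and that for some $\delta>0$:
\begin{equation}\label{sign}
k^2+k_t^2+\chi^2\le\delta^2\quad\Longrightarrow\quad k_x\tanh(x-x_0)\le-\delta.
\end{equation}
Functions of the variable $\xi$ dual to $x$ are identified with Fourier multipliers. We write $\Lambda=\br\xi=(1+\xi^2)^{1/2}$ and:
$$m_{a,s}=\br\xi^{-a}\br{\xi/\theta}^{-s},\qquad \mathcal E(\psi)=\big(\|\psi_t\|^2+\e^2\|\psi_x\|^2\big)^{1/2}.$$

\begin{lemma}\label{energy}
There is an integer $a\ge1$, depending only on $T,\delta$ and the $\mathcal C^2$ bounds of the coefficients, such that the following holds if $j\ge a+10$. There are constants $C_s$, and $\e_0>0$ involving the bounds on at most $a+10$ derivatives of the coefficients, such that for $\e\le\e_0$, $\theta\ge C_s$ and $m=m_{a+1,s}$:
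\begin{equation}\label{est}
\mathcal E(mp)\le C_s\big(\e^{-1}\|m\mathcal Pp\|+\|m\mathcal Qp\|\big).
\end{equation}
Here $p$ is any real function with all derivatives in $L^2$, such that $p=0$ near $t=-T$ and $p_t=0$ near $t=T$.
\end{lemma}

\begin{proof}
Put $N(\psi)=\|\psi\|+\|\Lambda^{-1}\psi_t\|$. Poincar\'e's inequality in $t$ gives $N(\psi)\le C\mathcal E(\psi)$ when $\psi$ vanishes at $t=-T$. In Steps 1--4 we prove that for $m=m_{a',s}$ with $a'\in\{a,a+1\}$, and all $\theta\geq 1$:
\begin{equation}\label{weak}
\mathcal E(mp)\le C_s\big(\e^{-1}\|m\mathcal Pp\|+\|m\mathcal Qp\|+\e N(mp)\big).
\end{equation}
The last term is removed in Step 5.

\medskip

{\bf 1.} Let $\alpha$ be a coefficient, and let $\hat\alpha(\eta,t)$ be the Fourier transform in $x$ of $\alpha$ minus its value at infinity. By (\ref{B}):
\begin{equation}\label{four}
\int|\hat\alpha(\eta,t)|\,\br\eta^{a+6}\br{\eta/\theta}^s\,d\eta\le C_s\qquad\forall s\geq 0.
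\end{equation}
Taylor's formula and Peetre's inequality give:
$$\Big|\frac{m(\xi+\eta)}{m(\xi)}-1-\eta\frac{m'(\xi)}{m(\xi)}\Big|\le C_s\br\xi^{-2}\br\eta^{a+5}\br{\eta/\theta}^s.$$
Hence, by Young's inequality:
\begin{equation}\label{comm}
\|m(\alpha f)-\alpha\,mf+i\alpha_x\,m'f\|\le C_s\|\Lambda^{-2}mf\|,\qquad \|[m,T_i]f\|\le C_s\|\Lambda^{-1}mf\|.
\end{equation}
In the same way, $[\nu,\alpha]\Lambda$ is bounded on $L^2$ whenever $|\nu'|\le C\br\xi^{-1}$ and $\alpha\in\mathcal C^4$ is constant for large $|x|$.

Let $\psi=mp$ and $\sigma=-\xi m'/m$. With $\nu_0=\br{\xi/\theta}^{-1}$ and $\nu_1=(\xi/\theta)\nu_0$ we have:
\begin{equation}\label{sigma}
\sigma=a'\nu_0^2+(a'+s)\nu_1^2-a'\Lambda^{-2},\qquad\nu_0^2+\nu_1^2=1.
\end{equation}
By (\ref{comm}), the function $m\mathcal Pp$ equals:
\begin{equation}\label{conj}
\begin{split}
&\psi_{tt}+\e^2\big(k\psi_{xx}+2k\gamma\psi_{xt}\big)\\
&\qquad+\e^2\big(-k_x\sigma\psi_x+T_1\psi_x+T_2\psi_t-2(k\gamma)_x\sigma\psi_t\big),
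\end{split}
\end{equation}
up to an error of norm at most $C_s\e^2N(\psi)$.

\medskip

{\bf 2.} Fix $\varphi\in\mathcal C_c^\infty(\R)$ with $\varphi(x)=x-x_0$ for $|x|\le R$. Fix also $\vartheta\in\mathcal C_c^\infty((-1,1),[0,1])$ equal to $1$ near $0$. For constants $C_1,C_2,\tau\ge1$ to be chosen, define:
\begin{equation*}
\begin{split}
&\omega=\cosh(\tau\varphi),\qquad\beta=\sinh(\tau\varphi),\qquad b=2C_1\,\omega\,k_t\,\vartheta(C_1^2k),\\
&c=\tfrac12\beta'-\omega\big(\tau+C_2k+\e\tau\tanh(\tau k)\big).
\end{split}
\end{equation*}
Note that $\beta'=\tau\omega$ and $|\omega'|\le\tau\omega$ on the support of $k$. Let $I$ be the integral of the product of (\ref{conj}) with $\beta\psi_x+b\psi_t+c\psi$.

Three kinds of constants will occur. Constants $C$ depend only on $T$ and the $\mathcal C^2$ bounds of the coefficients. Constants $C'$ may depend also on $a,s,C_1,C_2$, but not on $\tau$. Constants $C_s$ may depend on everything except $\e,\theta,p$. A term bounded by $C_s\e N(\psi)\mathcal E(\psi)$ is called negligible. By Step 1:
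\begin{equation}\label{upper}
I\le C_s\big(\e^{-1}\|m\mathcal Pp\|+\e N(\psi)\big)\mathcal E(\psi).
\end{equation}

We now integrate by parts. There are no boundary terms, as $\psi_t$, $k$ and $c_t$ vanish near $t=\pm T$. Up to negligible terms, the first line of (\ref{conj}) contributes:
$$\int A_1\psi_t^2+\e^2A_2\psi_x^2+\e^2A_3\psi_x\psi_t+\tfrac12c_{tt}\psi^2,$$
where:
\begin{equation*}
\begin{split}
A_1&=\tfrac12\beta'-c-\tfrac12b_t-\e^2(k\gamma b)_x,\\
A_2&=-k\big(\tfrac12\beta'+c\big)+\tfrac12(kb)_t-\beta\big(\tfrac12k_x+(k\gamma)_t\big),\\
A_3&=-(kb)_x-2k\gamma c.
\end{split}
\end{equation*}

\medskip

{\bf 3.} On the support of $b$ we have $|k|\le C_1^{-2}$, so that $|kb|\le C\omega|k|^{1/2}$. Therefore, if $\e\le1/C$:
\begin{equation*}
\begin{split}
A_1&\ge\omega\big(\tfrac34\tau-C'\big),\qquad |A_3|\le\omega\big(C\tau|k|^{1/2}+C'\big),\\
A_2&\ge\omega\big(C_1k_t^2+C_2k^2+\e\tau k\tanh(\tau k)-CC_1^3|k|-C\big).
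\end{split}
\end{equation*}
It follows that:
$$\e^2|A_3\psi_x\psi_t|\le\tfrac18\tau\omega\psi_t^2+\e^2\omega\big(C\e^2\tau|k|+C'/\tau\big)\psi_x^2,$$
and here $C\e^2\tau|k|\le\e\tau|k|\le\e\tau k\tanh(\tau k)+1$. In $\frac12c_{tt}\psi^2$, the part with the factor $\e$ is negligible. The integral of the other part is bounded by $C'\int\omega\psi_t^2$, by Poincar\'e's inequality on each line $x=\mathrm{const}$.

Consider now the second line of (\ref{conj}). Its product with $c\psi$ is negligible. We keep the term $-\e^2\int\beta k_x(\sigma\psi_x)\psi_x$. Since $T_1$ commutes with multiplication by functions of $x$, and $|\beta|\le\omega$:
$$\Big|\int\beta\psi_x\,T_1\psi_x\Big|\le C\int\omega\psi_x^2.$$
Each remaining product contains $\psi_t$ in at least one factor. By Step 1 we have $\|\omega^{1/2}\sigma f\|\le C'\|\omega^{1/2}f\|+C_s\|\Lambda^{-1}f\|$. So these products are bounded by $\e^2\int\omega\psi_x^2+C'\int\omega\psi_t^2$, plus negligible terms.

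Given $C_1$, choose $C_2$ so that $C_2k^2-CC_1^3|k|\ge C_1k^2-1$, and then $\tau$ large compared with all the constants $C'$. Up to negligible terms, we obtain:
\begin{equation}\label{lower}
I\ge\int\omega\psi_t^2+\e^2\int\omega\big(C_1(k^2+k_t^2)-C_0\big)\psi_x^2-\e^2\int\beta k_x(\sigma\psi_x)\psi_x.
\end{equation}
The constant $C_0$ is of the first kind, so it is independent of $a,s$ and $C_1$.

\medskip

{\bf 4.} Fix an integer $a\ge(C_0+1)/\delta$. Given $s$, choose $C_1$ with:
$$C_1\delta^2\ge C_0+1+(a+1+s)\sup|k_x|,$$
and put $A=\omega\big(C_1(k^2+k_t^2+\chi^2)-C_0\big)$. We claim that:
\begin{equation}\label{pos}
A-\varsigma\beta k_x\ge\omega\qquad\forall\varsigma\in[a,a+1+s].
\end{equation}
Where $k^2+k_t^2+\chi^2\ge\delta^2$, this follows from the choice of $C_1$. Elsewhere (\ref{sign}) and $\tau\ge1$ give $-\beta k_x\ge\delta\omega$, and it follows from the choice of $a$.

We use (\ref{sigma}), and commute $\nu_0,\nu_1$ with $A$ and $\beta k_x$. Up to an error bounded by $C_s\|\psi\|\|\psi_x\|$, this gives:
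\begin{equation*}
\begin{split}
\int A\psi_x^2-\beta k_x(\sigma\psi_x)\psi_x&=\int(A-a'\beta k_x)|\nu_0\psi_x|^2+\big(A-(a'+s)\beta k_x\big)|\nu_1\psi_x|^2\\
&\ge\|\psi_x\|^2.
\end{split}
\end{equation*}
Hence (\ref{lower}) yields $I\ge\mathcal E(\psi)^2-C_s\e^2\|\chi\psi_x\|^2$, up to negligible terms. By (\ref{comm}), $\|\chi\psi_x\|\le\|m\mathcal Qp\|+C_s\|\psi\|$. Together with (\ref{upper}), this proves (\ref{weak}).

\medskip

{\bf 5.} Take first $m_0=m_{a+1,0}$. For $\e\le\e_0$ the last term of (\ref{weak}) is absorbed in the left hand side, so (\ref{est}) holds for $s=0$. This is the last restriction on $\e$.

Now let $s$ be arbitrary, and put:
$$n=\br{\xi/\theta}^{-s},\qquad m=m_0n,\qquad\tilde m=\theta^{-1}m_{a,s+1}.$$
Then $\tilde m\le m$ and $\tilde m\le\theta^{-1}\Lambda m$. We have:
$$\Big|\frac{n(\xi+\eta)}{n(\xi)}-1\Big|\le C_s\,\theta^{-1}\br{\xi/\theta}^{-1}|\eta|\br{\eta/\theta}^{s+1},$$
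so (\ref{four}) gives $\|m_0[n,\alpha]f\|\le C_s\|\Lambda^{-1}\tilde mf\|$ for every coefficient $\alpha$. The same holds for elementary operators. Consequently:
$$\e^{-1}\|m_0[n,\mathcal P]p\|+\|m_0[n,\mathcal Q]p\|\le C_s\mathcal E(\tilde mp).$$
Write $D=\e^{-1}\|m\mathcal Pp\|+\|m\mathcal Qp\|$. We apply the case $s=0$ of (\ref{est}) to $np$, and then (\ref{weak}) with the weight $m_{a,s+1}$:
$$\mathcal E(mp)\le C_s\big(D+\mathcal E(\tilde mp)\big)\le C_s\big(D+\e N(\tilde mp)\big)\le C_s\big(D+\theta^{-1}\mathcal E(mp)\big).$$
For $\theta$ large in terms of $s$, the last term is absorbed.
\end{proof}

\section{The linearized equations: a proof of Theorem \ref{lin}}

Choose open sets $\Omega\Subset\Omega'\Subset\Omega''\Subset Q$ with $\overline{\Omega''}\cap\Sigma(K,x_0)=\emptyset$. Extend $B$ to a positive smooth function on $\R^2$, equal to $1$ outside a compact set. Extend $F$ by Stein's extension operator, which is bounded in every $W^{i,2}$, and cut it off so that its support lies in $\Omega'$.

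The reductions below use at most six derivatives of the data to bound the coefficients in $\mathcal C^2$, and they lower the index in (\ref{B}) by at most six. We write $\B$ for $\B_{j-6}$. We let $a$ be given by Lemma \ref{energy} and put $j=a+16$.

\medskip

{\bf 1.} We first make $\Pi$ diagonal. The field $Y=\partial_y-(\Pi_{12}/\Pi_{11})\partial_x$ satisfies $\Pi(Y,\partial_x)=0$ and $Y-\partial_y\in\e^2\B_j$. On a slightly smaller rectangle, let $\tilde x$ solve $Y\tilde x=0$, with $\tilde x=x$ on a horizontal line. Differentiating the flow of $Y$ and using Gronwall's inequality, we get $\tilde x-x\in\e^2\B_j$. In the coordinates $(\tilde x,y)$ the tensor $\Pi$ is diagonal, (\ref{hyp}) persists with a lower index, and the image of $\Omega$ lies in $\Omega'$ for small $\e$. We drop the tilde. Now:
$$\Pi_{22}/\Pi_{11}=\det\Pi/\Pi_{11}^2\in\e^2K+\e^4\B.$$

The $(1,1)$ component of (\ref{lineq}) defines:
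\begin{equation}\label{zeta}
\zeta=(\nabla_1w_1-F_{11})/\Pi_{11}.
\end{equation}
The other two components become:
\begin{equation*}
\begin{split}
\partial_yw_1+\partial_xw_2-2\Gamma^1_{12}w_1-2\Gamma^2_{12}w_2&=2F_{12},\\
\nabla_2w_2-\frac{\Pi_{22}}{\Pi_{11}}\nabla_1w_1&=F_{22}-\frac{\Pi_{22}}{\Pi_{11}}F_{11}.
\end{split}
\end{equation*}
Here $\Gamma^1_{12}-B_y/B$, $\Gamma^2_{12}$, $\Gamma^1_{22}$ and $\Gamma^2_{22}$ belong to $\e^2\B$. Substitute $w_i=e_iW_i$, where $e_1\in B^2+\e^2\B$ and $e_2\in1+\e^2\B$ solve $\partial_ye_1=2\Gamma^1_{12}e_1$ and $\partial_ye_2=\Gamma^2_{22}e_2$. After division by $e_2$ we get a system $LW=f$ of the form:
\begin{equation}\label{sys}
\begin{split}
\mu\,\partial_yW_1+\partial_xW_2+\e^2c_1W_2&=f_1,\\
\partial_yW_2-\e^2\big(\kappa\,\partial_xW_1+c_2W_1\big)&=f_2,
\end{split}
\end{equation}
with $\mu\in B^2+\e^2\B$, $\kappa\in B^2K+\e^2\B$ and $c_1,c_2\in\B$. We have to solve it only in $\Omega'$. So we multiply $\mu-B^2$, $\kappa$, $c_1$, $c_2$ by a fixed cut-off function equal to $1$ near $\overline{\Omega''}$, and regard them as compactly supported functions on $\R^2$.

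\medskip

{\bf 2.} Let $r,\lambda\in\mathcal C_c^\infty(\Omega')$, and let $G=L^*(r,\lambda)$, that is:
$$G_1=-(\mu r)_y+\e^2\big((\kappa\lambda)_x-c_2\lambda\big),\qquad G_2=-r_x-\lambda_y+\e^2c_1r.$$
Put $p=\int_{-\infty}^yr\,dy'$ and $q=\lambda+p_x$. Then:
\begin{equation}\label{pot}
\begin{split}
&q_y=\e^2c_1p_y-G_2,\\
&(\mu p_y)_y+\e^2\big((\kappa p_x)_x-c_2p_x\big)-\e^2\big((\kappa q)_x-c_2q\big)=-G_1.
\end{split}
\end{equation}
The function $p$ need not vanish outside $\Omega'$. However, there we have $p_y=0$ and $p_x=q$. This is what allows holes in the domain.

We pass to the coordinates $(x,t)$ with $t=\int_0^yB^{-2}dy'$, and take $T$ so large that all the compact supports above lie in $|t|<T$. Then $\partial_y$ becomes $B^{-2}\partial_t$, and $\partial_x$ becomes $\partial_x+\gamma\partial_t$, for a fixed smooth $\gamma$ vanishing for large $|x|$. The first equation of (\ref{pot}) gives:
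\begin{equation}\label{q}
q=\e^2\Big(c_1p-\int_{-T}^t(\partial_tc_1)\,p\Big)-\int_{-T}^tB^2G_2.
\end{equation}
Insert this in the second equation. Since $\mu B^{-2}\in1+\e^2\B$, the coefficient of $p_{tt}$ lies in $B^{-2}+\e^2\B$, and every other term containing $p$ has a factor $\e^2$. Divide by the coefficient of $p_{tt}$. Fix also a smooth $\chi$ equal to $0$ on $\Omega'$ and to $1$ outside $\Omega''$, so that $\chi p_x=\chi q$. We obtain:
$$\mathcal Pp=T_4G_1+T_5G_2+T_6\partial_xG_2,\qquad\mathcal Qp=T_7G_2,$$
where $\mathcal P,\mathcal Q$ are as in (\ref{PQ}), all $T_i$ are elementary, and $k\in B^4K+\e^2\B$ on $\overline{\Omega''}$.

At every point of $\overline{\Omega''}$ where $B^4K$ and $\partial_t(B^4K)$ vanish, we have $(x-x_0)\partial_x(B^4K)<0$, by the choice of $\Omega''$. By compactness, (\ref{sign}) holds for all small $\e$, with $\delta\in(0,1)$ depending only on $B,K,x_0,\Omega''$. Thus Lemma \ref{energy} applies. Since $r=B^{-2}p_t$ and $\lambda=q-p_x-\gamma p_t$, it gives, with $m=m_{a+1,s}$:
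\begin{equation}\label{adj}
\|m(r,\lambda)\|\le C_s\e^{-2}\|\Lambda m\,L^*(r,\lambda)\|.
\end{equation}

\medskip

{\bf 3.} By (\ref{adj}) and the Hahn-Banach theorem, (\ref{sys}) has a distributional solution $W$ in $\Omega'$ with:
$$\|(\Lambda m)^{-1}(B^2W)\|\le C_s\e^{-2}\|m^{-1}(B^2f)\|\le C_s\theta^{a+3}|F|_{s+a+1,\theta}.$$
The factor $B^2$ comes from $dx\,dy=B^2dx\,dt$. Since $(\Lambda m)^{-1}\ge\br{\xi/\theta}^s$, the right hand side bounds $\theta^{-i}\|\partial_x^iW\|$ for $i\le s$.

For small $\e$, the system (\ref{sys}) can be solved for $\partial_tW$, in terms of $\partial_xW$, $W$ and $f$. Differentiating it repeatedly, we get the same bound for all derivatives of order $i\le s$ in $L^2(\Omega')$. We use this with $s+1$ in place of $s$, recall (\ref{zeta}), and return to the original coordinates. This proves (\ref{lineq}). \qed

\section{A Newton iteration with smoothing}

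Let $\Omega\subset\R^2$ be a bounded open set with smooth boundary, and let $\ell\ge3$ be an integer. For $\theta\ge\theta_0\geq 2$, let $\mathcal W_\theta$ be the set of vector fields $W$ on $\R^2$ with Fourier support in the closed ball of radius $\theta$ and with $\|W\|_{W^{\ell,2}(\R^2)}\le\theta_0^{-\ell}$.

\begin{lemma}\label{NM}
Let $\mathcal F(W)$ be a polynomial of degree at most $4$ in $(W,\nabla W)$, whose coefficients have $\mathcal C^i(\bar\Omega)$ norms at most $C_i\theta_0$ for every $i$. Assume that for all $s$, all $\theta\ge\max\{\theta_0,C_s\}$, all $W\in\mathcal W_\theta$ and all smooth $F$, there is $Z$ with:
\begin{equation}\label{right}
\mathcal F'(W)Z=F\ \mbox{ in }\Omega,\qquad|Z|_{s,\theta}\le C_s\theta^\ell|F|_{s+\ell,\theta}.
\end{equation}
Assume that $\|\mathcal F(0)\|_{L^2(\Omega)}\le\theta_0^{-A}$, where $A=20(\ell+5)$. If $\theta_0$ is large, in terms of $\Omega,\ell$ and finitely many of the constants above, then $\mathcal F(W)=0$ in $\Omega$ for some $W\in\mathcal C^\infty(\R^2)$ with $\|W\|_{W^{\ell,2}}\le\theta_0^{-\ell}$.
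\end{lemma}

\begin{proof}
{\bf 1.} Put $W_0=0$ and $\theta_{n+1}=\theta_n^{3/2}$. Suppose that $W_n\in\mathcal W_{\theta_n}$ and that $\delta_n=\|\mathcal F(W_n)\|_{L^2(\Omega)}\le\theta_n^{-A}$. Write $\theta=\theta_n$. By Bernstein's inequality, $|\mathcal F(W_n)|_{i,\theta}\le C_i\theta$ for all $i$. Interpolation between $L^2$ and $W^{10i,2}$ then gives $|\mathcal F(W_n)|_{i,\theta}\le C_i\theta\,\delta_n^{9/10}$.

Take $s=s_n\ge4A$, and let $Z$ solve (\ref{right}) with $F=-\mathcal F(W_n)$. Extend $Z$ to $\R^2$ by Stein's operator, so that:
$$\|Z\|_{W^{i,2}(\R^2)}\le C_s\theta^{i+\ell+1}\delta_n^{9/10}\qquad\forall i\le s.$$
Put $W_{n+1}=W_n+SZ$, where $S$ is the Fourier projection on the ball of radius $\theta_{n+1}$. Then:
$$\|SZ\|_{\mathcal C^1}\le C_s\theta^{\ell+4}\delta_n^{9/10},\qquad\|Z-SZ\|_{W^{1,2}}\le C_s\theta^{\ell+3-s/2}.$$
We choose $s_0=4A$, and let $s_n$ tend to infinity so slowly that every constant in the $n$-th step is at most $\theta_n/2$. This is possible if $\theta_0$ is large. Taylor's formula now gives:
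\begin{equation}\label{rec}
\delta_{n+1}\le\theta_n^{2\ell+10}\max\big\{\delta_n^{9/5},\ \theta_n^{-s_n/2}\big\}.
\end{equation}

{\bf 2.} We may assume that no $\delta_n$ vanishes, and write $\delta_n=\theta_n^{-a_n}$. Since $2\ell+10=A/10$, the bound (\ref{rec}) implies:
$$a_{n+1}\ge\min\Big\{\frac{11}{10}a_n,\ \frac3{10}s_n\Big\}.$$
So $a_{n+1}\ge A$. Also $\|W_{n+1}-W_n\|_{W^{\ell,2}}\le\theta_n^{2\ell+2-9A/10}\le\theta_n^{-\ell-1}$, and summation gives $W_{n+1}\in\mathcal W_{\theta_{n+1}}$. Thus the induction continues, and $a_n\to\infty$. For every $i$, the bounds:
$$\|W_{n+1}-W_n\|_{W^{i,2}}\le C_i\,\theta_{n+1}^i\,\theta_n^{\ell+2-9a_n/10}$$
are summable. Hence $W_n$ converges in every $W^{i,2}(\R^2)$ to a solution.
\end{proof}

\section{Rolling up the surface: a proof of Theorem \ref{main}}

{\bf 1.} Keeping $B$ unchanged near $E$, extend it to a positive smooth function on $\R^2$. Choose $\Omega\supset E$ with smooth boundary and $\bar\Omega\cap\Sigma(K,x_0)=\emptyset$, and a rectangle $Q\Supset\Omega$.

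The change of variable $x\mapsto-e^{-\lambda x}$ replaces $B$ by $e^{\lambda x}B/\lambda$. It is increasing, so it preserves the hypothesis on $\Sigma$. Taking $\lambda$ large, we may thus assume that $B_x>0$ on $\bar Q$. Then $(x,y)\mapsto(y,B)$ is an embedding of $\bar Q$ in $\R^2$.

\medskip

{\bf 2.} We look for an approximate solution of (\ref{iso}) of the form $U_\e=\sum_{i=0}^N\e^{2i}U_i$, where $U_0=(y,x,B)$ and $U_i=(z_i,\phi_i,\rho_i)$. The terms of order $\e^{2i}$ give:
$$2\partial_yz_i=F_{22},\qquad\partial_xz_i+B^2\partial_y\phi_i=F_{12},\qquad2B\rho_i+2B^2\partial_x\phi_i=F_{11},$$
where $F$ is determined by $U_0,\dots,U_{i-1}$. We find $z_i$ and $\phi_i$ by integration in $y$, and then $\rho_i$ algebraically. So for each $N$ we have $g_{U_\e}-g=O(\e^{2N+2})$ in every $\mathcal C^i(\bar Q)$.

\medskip

{\bf 3.} Let $U=U_0+\e^2V$, and let $u$ be given by (\ref{scroll}). In the orthonormal frame of cylindrical coordinates in $\R^3$:
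\begin{equation*}
\begin{split}
\partial_iu&=\big(\e\partial_i\rho,\ \rho\,\partial_i\phi,\ \partial_iz\big),\\
\partial_{ij}u&=\big(\e\partial_{ij}\rho-\e^{-1}\rho\,\partial_i\phi\,\partial_j\phi,\ \ \partial_i\rho\,\partial_j\phi+\partial_j\rho\,\partial_i\phi+\rho\,\partial_{ij}\phi,\ \ \partial_{ij}z\big).
\end{split}
\end{equation*}
Define $\alpha_1,\alpha_2$ by $d\rho=\alpha_1\rho\,d\phi+\alpha_2dz$. The unit normal is:
$$\vec n=\big(1+\e^2\alpha_1^2+\e^2\alpha_2^2\big)^{-1/2}(-1,\e\alpha_1,\e\alpha_2).$$
Let $\Pi_{ij}=\e\,\partial_{ij}u\cdot\vec n$, and let $\nabla$ be the Levi-Civita connection of $g_U$. The formulas above give $\Pi=B\,dx^2+O(\e^2)$ and $g_U=g+O(\e^2)$. The Gauss equation gives:
$$\det\Pi=\e^2K_{g_U}\det g_U=\e^2B^2K+O(\e^4).$$
Each remainder is the indicated power of $\e$ times a smooth function of $x,y,\e$ and the derivatives of $V$ up to order three. Therefore (\ref{hyp}) holds whenever $V\in\B_{j+3}$.

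Given $w$ and $\zeta$, the variation $\dot u=(\nabla u)g_U^{-1}w+\e\zeta\vec n$ changes the induced metric by $2(\sym\nabla w-\zeta\Pi)$. In the cylindrical frame $\dot u=(\e\dot\rho,\rho\dot\phi,\dot z)$. Hence the corresponding $\dot U$ is a linear function of $(w,\zeta)$ with coefficients in $\B_j$.

\medskip

{\bf 4.} We apply Lemma \ref{NM} to $\mathcal F(W)=g_{U_\e+W}-g$, with $\theta_0=1/\e$. The parameters are chosen in the following order. The bound $\|V\|_{\mathcal C^9}\le\|U_1\|_{\mathcal C^9}+1$ determines $M_0,\dots,M_6$, and hence $j$ in Theorem \ref{lin}. We put $\ell=j+6$, take $2N\ge A$, and finally take $\e$ small.

For $W\in\mathcal W_\theta$ we have $U_\e+W=U_0+\e^2V$, where $V$ satisfies the above bound. By Bernstein's inequality, $V\in\B_{j+3}$ with uniform constants. So Step 3 and Theorem \ref{lin} give (\ref{right}), while Step 2 gives $\|\mathcal F(0)\|_{L^2}\le\e^A$. We obtain a smooth solution $U=(z,\phi,\rho)$ of (\ref{iso}) in $\Omega$, with $\|U-U_0\|_{\mathcal C^1(\bar Q)}\le C\e^2$.

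The map $u$ is then an isometric immersion of $\Omega$. By Step 1, $(z,\rho)$ is an embedding of $\bar Q$ for small $\e$. Since $z$ and $\rho$ are determined by the point $u$, the map $u$ is an embedding. \qed

\bigskip

\noindent{\bf Proof of Corollary \ref{cor}.}
Enclose $E$ in a closed disc $D\subset M$, and use polar coordinates centered at a point $P\notin D$, with angle $x$ and radius $y$. The angle is single-valued near $D$, because $D$ is simply connected.

(i) Let $Z$ be the curve $\{K=0\}$, and let $\Theta$ be the restriction of the exponential map to the two-dimensional manifold $TZ$. By Sard's theorem we may choose $P$ to be a regular value of $\Theta$. If $X\in E$ and $K=K_y=0$ at $X$, then the vector $-y\,\partial_y\in T_XZ$ belongs to $\Theta^{-1}(P)$. These vectors form a compact subset of a discrete set. Hence $S=E\cap\{K=K_y=0\}$ is finite, and Theorem \ref{main} applies to every compact subset of $E\setminus S$.

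(ii) We may assume that $E_+=\{K\ge0\}$ is nonempty and contained in $E$. Let $[x_-,x_+]$ be the range of $x$ on $E_+$. The interior of $E_+$ is connected, so it meets every ray with $x_-<x<x_+$.

A geodesic tangent to $\partial E_+$ cannot meet the interior of $E_+$. Otherwise so would a nearby geodesic leaving $E_+$ at the point of tangency, contrary to convexity. Hence $K=K_y=0$ only where $x=x_\pm$. At such points $K_x\ne0$, and $K<0$ nearby for $x\notin[x_-,x_+]$. So $K_x>0$ at $x_-$ and $K_x<0$ at $x_+$. Theorem \ref{main} applies with any $x_0\in(x_-,x_+)$. \qed

\section{Shallow shells of mixed type: a proof of Theorem \ref{MA}}

{\bf 1.} Enlarging $\Omega$ slightly, we may assume that its boundary is smooth. Let $Q\Supset\Omega$ be a rectangle. Choose a smooth symmetric tensor $H$ with $-\frac12\mathrm{curl}^T\mathrm{curl}\,H=f$. In case (ii), take $H=\nabla v_0\otimes\nabla v_0$. For $v$ scalar and $w$ with values in $\R^2$, define:
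$$\mathcal G_h(v,w)=2\,\sym\nabla w+\nabla v\otimes\nabla v+h^2(\nabla w)^T\nabla w-H.$$
The equation $\mathcal G_0(v,w)=0$ implies $\det\nabla^2v=f$.

Put $v_\e=x^2/(2\e)+\e V$, so that $\det\nabla^2v_\e=V_{yy}+\e^2\det\nabla^2V$. By repeated integration in $y$ we find $V=\sum_{i=0}^N\e^{2i}V_i$ with $\det\nabla^2v_\e=f+O(\e^{2N+2})$ on $\bar Q$. Then $H-\nabla v_\e\otimes\nabla v_\e$ differs by $O(\e^{2N+2})$ from a tensor annihilated by $\mathrm{curl}^T\mathrm{curl}$, that is, from a symmetric gradient. So $\mathcal G_0(v_\e,w_\e)=O(\e^{2N+2})$ in every $\mathcal C^i(\bar Q)$, for some smooth $w_\e$.

The linearization is:
$$\mathcal G_0'(v,w)(\dot v,\dot w)=2\,\sym\nabla(\dot w+\dot v\nabla v)-2\dot v\,\nabla^2v.$$
It has the form (\ref{lineq}), with the flat connection, $\Pi=\e\nabla^2v$ and $\zeta=\dot v/\e$. For $(v,w)\in(v_\e,w_\e)+\mathcal W_\theta$ and $\theta_0=1/\e$, condition (\ref{hyp}) holds with $B=1$ and $K=f$. We choose $j,\ell,N,\e$ as in Step 4 of Section 8, taking each of $M_0,\dots,M_j$ larger by $1$ than is needed here. Lemma \ref{NM} gives smooth $v,w$ with $\mathcal G_0(v,w)=0$ in $\Omega$ and $v_{xx}=1/\e+O(\e)$. This proves (i).

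\medskip

{\bf 2.} Now fix $\e$, $v$ and $w$. The equation $\mathcal G_0'(v,w)Z=F$ in $\Omega$ has a solution $Z\in\mathcal C^\infty(\R^2)$ for every smooth $F$. Indeed, Lemma \ref{NM} applies to $\mathcal F(W)=\mathcal G_0'(v,w)W-\delta F$, with $\theta_0$ large and then $\delta>0$ small. Solving such equations successively, we find for any $N$ a polynomial in $h^2$ with smooth coefficients:
$$(v^h,w^h)=(v,w)+\sum_{i=1}^Nh^{2i}Z_i,\qquad\mathcal G_h(v^h,w^h)=O(h^{2N+2})\ \mbox{ in }\Omega.$$

For a pair $(\tilde v,\tilde w)$ put $\Phi=\mathrm{id}+h^2\tilde w$, and let $\nabla^\Phi$ be the pull-back of the flat connection by $\Phi$. Then:
$$\mathcal G_h'(\tilde v,\tilde w)(\dot v,\dot w)=2\,\sym\nabla^\Phi\big((\nabla\Phi)^T\dot w+\dot v\,d\tilde v\big)-2\dot v\,\nabla^\Phi d\tilde v.$$
This is again of the form (\ref{lineq}), with $\Pi=\e\nabla^\Phi d\tilde v$.

Take $\theta_0=1/h$ and $(\tilde v,\tilde w)\in(v^h,w^h)+\mathcal W_\theta$. As $h\to0$, the Christoffel symbols of $\nabla^\Phi$ and the tensor $\Pi-\e\nabla^2v$ tend to zero in $\mathcal C^j(\bar Q)$. Hence, for small $h$, (\ref{hyp}) holds with the constants $M_0,\dots,M_j$ of Step 1, and with higher constants independent of $h$ and $\theta$. Theorem \ref{lin} therefore applies with the same $\e$.

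For $2N\ge A$ and all small $h$, Lemma \ref{NM} gives smooth $(\tilde v^h,\tilde w^h)$ with $\mathcal G_h(\tilde v^h,\tilde w^h)=0$ in $\Omega$ and $(\tilde v^h,\tilde w^h)=(v,w)+O(h^2)$ in $\mathcal C^3(\bar\Omega)$. The fields:
$$w_h=\Big(\tilde w^h,\ \frac{\tilde v^h-v}h\Big)$$
are equibounded in $\mathcal C^3$, and (\ref{match}) is the equation $h^2\mathcal G_h(\tilde v^h,\tilde w^h)=0$. \qed

\end{document}
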